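# Circle squaring with locally closed pieces and boundaries of optimal dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A,B\subseteq\mathbb R^k$ be bounded sets of the same positive measure, and suppose that the larger of the upper box dimensions of their boundaries is $s<k$. We show that, for every $\varepsilon>0$, they are equidecomposable by translations using pieces whose boundaries have upper box dimension at most $s+\varepsilon$. For the disk and the square, $O(1/\varepsilon)$ pieces suffice, and this order is best possible. These pieces can also be taken locally closed, with boundaries of $\sigma$-finite length. This lowers the previous dimension bound from $1.987$ to $1+\varepsilon$ and answers a question of Unger, Varadarajan and Weilacher.

## 1. Introduction

An *equidecomposition* of $A$ and $B$ is a partition $A=A_1\sqcup\dots\sqcup A_m$ together with vectors $v_l$ such that $B=(A_1+v_1)\sqcup\dots\sqcup(A_m+v_m)$. Only translations are used in this paper.

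We write $\lambda$ for Lebesgue measure and $N(E,\delta)$ for the least number of closed cubes of side $\delta$ that cover $E$. The upper box dimension is
$$\dim E=\limsup_{\delta\to0}\frac{\log N(E,\delta)}{\log(1/\delta)}.$$
Our standing hypothesis is
$$A,B\subseteq\mathbb R^k\text{ are bounded},\qquad \lambda(A)=\lambda(B)>0,\qquad s:=\max(\dim\partial A,\dim\partial B)<k.\tag{H}$$

### Previous results

Laczkovich [5, 6] proved that (H) implies equidecomposability, solving Tarski's circle squaring problem. The regularity of the pieces has since been improved several times.

- Grabowski, Máthé and Pikhurko [3] obtained pieces that are Lebesgue and Baire measurable.
- Marks and Unger [7] obtained Borel pieces when $A$ and $B$ are Borel.
- Máthé, Noel and Pikhurko [9] obtained pieces whose boundaries have upper box dimension less than $k$. For the disk and the square their bound is $1.987$, and their pieces are Boolean combinations of $F_\sigma$ sets.
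- Unger, Varadarajan and Weilacher [10] obtained pieces that are countable unions of Boolean combinations of open sets and translates of $A$ and $B$. For the disk and the square, these pieces are both $F_\sigma$ and $G_\delta$. They asked whether the circle can be squared with Boolean combinations of open sets [10, Question 1.2].

Boolean combinations are always finite.

### New results

A *box* is a product of $k$ nonempty bounded intervals of the form $[a,b)$.

**Theorem 1.** *Assume (H) and let $\zeta>0$. There is $C=C(A,B,\zeta)$ such that for every $\varepsilon\in(0,1]$ there are an equidecomposition of $A$ and $B$, with pieces $A_1,\dots,A_m$, and a compact set $Z$ with $\dim Z\le\zeta$, satisfying the following.*

*(a) $m\le C/\varepsilon$.*

*(b) $\dim\partial A_l\le\max(s+\varepsilon,\zeta)$ for every $l$.*

*(c) The set $Z$ is contained in one piece. Every point of $\mathbb R^k\setminus Z$ has a neighbourhood in which each piece agrees with a Boolean combination of at most $2^{k+1}$ sets of the form $(A\cap Q)+\gamma$ or $(B\cap Q)+\gamma$, where $Q$ is a box and $\gamma\in\mathbb R^k$.*

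Taking $\zeta=\varepsilon$ gives boundary dimension at most $s+\varepsilon$. No equidecomposition can go below $s$, because
$$\partial A\subseteq\bigcup_l\partial A_l,\qquad \partial B\subseteq\bigcup_l(\partial A_l+v_l).\tag{1}$$
By (c), each piece is a countable union of Boolean combinations of open sets and translates of $A$ and $B$. Thus Theorem 1 contains the equidecomposition theorems of [3], [7] and [10].

A set is *locally closed* if it is the intersection of an open set and a closed set.

**Corollary 2.** *There is an absolute constant $C$ such that, for every $\varepsilon\in(0,1]$, a closed disk and a closed square of the same area are equidecomposable with at most $C/\varepsilon$ pieces, each of which*

- *is locally closed;*
- *has boundary of upper box dimension at most $1+\varepsilon$;*
- *has boundary of $\sigma$-finite length, and so of Hausdorff dimension at most $1$.*

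This answers [10, Question 1.2]. "Locally closed" cannot be improved to "open or closed". Indeed, the boundary circle of the unit disk is connected and would miss the open pieces. It would therefore lie in a single closed piece, which cannot fit in a square of side $\sqrt\pi<2$.

The relation between dimension and number of pieces is also sharp.

**Theorem 3.** *In every equidecomposition of a closed disk and a closed square with $m$ pieces, some piece has boundary of upper box dimension at least $1+\frac1{2m}$.*

So, for large $m$, the best boundary dimension achievable with $m$ pieces is $1+\Theta(1/m)$.

We do not optimise $C$. In particular, we do not claim to improve the bound of 9216 pieces announced by Marks and Unger [8]. Unlike [9], we allow pieces of measure zero.

### Method

We cut $A$ and $B$ into finer and finer cells, and pair cubes inside $A$ with congruent cubes inside $B$. What remains at scale $\delta$ has volume at most about $\delta^{k-s}$, so it can be packed into a very small cube. For a suitable fixed set of $O(r)$ translations, packing the remainder and bringing paired cubes together takes only $\delta^{-O(1/r)}$ steps.

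Think of this process as two infinite films, one for $A$ and one for $B$. The frames shrink so fast that they can all be laid out disjointly inside $A\cap B$. The equidecomposition advances the first film by one frame and rewinds the second by one frame. Points that are never paired are absorbed as in Hilbert's hotel.

The proof uses no earlier equidecomposition theorem. It borrows two known techniques: the Beneš network [1], and generic projections with Hölder inverse as in Hunt and Kaloshin [4].

Until Section 5, $|\cdot|$ and distances refer to the supremum norm.

## 2. Three lemmas

For an integer $r\ge3$, let $\theta=\theta_r\in(0,\frac12)$ be the root of
$$\theta^r+2\theta=1.$$
Since $(2\theta)^r\ge(1-2^{-r})^r\ge\frac12$, we have
$$\tfrac13<2^{-1-1/r}\le\theta<\tfrac12.\tag{2}$$

A *walk* is a finite sequence of reals whose consecutive differences lie in $\{\pm1,\pm\theta,\dots,\pm\theta^{r-1}\}$. Let $K_r\subseteq[-2,2]$ be the set of all sums
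$$\sum_{i\in I}c_i\theta^i,\qquad c_i\in\{\pm1,\pm(1-\theta)\},$$
where $I$ is a finite, possibly empty, set of nonnegative integers, any two of which differ by at least $r-1$.

**Lemma 4.**

*(a) For every $j\ge0$ there is a walk $P_j$ in $K_r$ from $0$ to $\theta^j$ with at most $3^{j/(r-1)}$ steps.*

*(b) For every $\tau>0$ there are $r(\tau)\ge3$ and $C_\tau$ such that $N(K_r,\delta)\le C_\tau\delta^{-\tau}$ for all $r\ge r(\tau)$ and $\delta\in(0,1]$.*

*(c) Two distinct points of a walk with $\ell$ steps are at distance at least $c_r\ell^{-(r-1)}$, where $c_r>0$ depends only on $r$.*

*Proof.* (a) For $j<r$, use a single step. For $j\ge r$ we have $\theta^j=\theta^{j-r}-2\theta^{j-r+1}$. Let $P_j$ be the concatenation of
$$P_{j-r},\qquad \theta^{j-r}-P_{j-r+1},\qquad (1-\theta)\theta^{j-r}-P_{j-r+1}.$$
By induction it has at most $3\cdot3^{(j-r+1)/(r-1)}=3^{j/(r-1)}$ steps.

Also by induction, every term of $P_j$ except the last has a representation as above with $I\subseteq[0,j-r]$. Indeed, the nonfinal terms of $P_{j-r+1}$ use only indices at most $(j-r)-(r-1)$, so the index $j-r$ may be added. The last term $\theta^j$ also lies in $K_r$.

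(b) Choose an integer $g\ge2$ with $\log_2(4g+1)\le\tau g$, and let $r>g$. Each block of $g$ consecutive integers contains at most one element of $I$. So there are at most $(4g+1)^{\lceil n/g\rceil}\le(4g+1)2^{\tau n}$ possibilities for the part of the sum with $i<n$. The rest has absolute value at most $2^{1-n}$.

(c) The difference of the two points is a nonzero algebraic integer $\sum_{i<r}b_i\theta^i$, with $b_i\in\mathbb Z$ and $\sum|b_i|\le\ell$. It has at most $r-1$ other conjugates, each of modulus $O_r(\ell)$. The product of all its conjugates is a nonzero integer. ∎

The next lemma supplies the positions of the frames. It is essential that the bound in (iii) depends only on the *earlier* time.

**Lemma 5.** *Let $0<\tau<1/12$ and $C_0\ge1$. There are $a,M>0$ and $c_0\in(0,1]$ with the following property. If $K\subseteq\mathbb R^k$ satisfies $N(K,\delta)\le C_0\delta^{-\tau}$ for all $\delta\in(0,1]$, then there are $q_1,q_2,\ldots\in[-5,5]^k$ such that*

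*(i) $q_{t+1}-q_t$ takes at most $M$ values;*

*(ii) $\dim\{q_t:t\ge1\}\le2\tau$;*

*(iii) $\operatorname{dist}(q_t+K,\;q_u+K)\ge c_0t^{-a}$ whenever $t<u$.*

*Proof.* Constants in this proof depend only on $\tau$ and $C_0$. We first construct a sequence in $\mathbb R^3$ and then project it.

Put $p=r(\tau)$ and $\varphi=\theta_p$, and use Lemma 4 with $p$ in place of $r$. Follow $P_j$ backwards, then follow $P_{j+1}$, and erase loops. This gives a self-avoiding walk $W_j$ in $K_p$ from $\varphi^j$ to $\varphi^{j+1}$, with $\ell_j\le2\cdot3^{(j+1)/(p-1)}$ steps.

By Lemma 4(c), distinct points of $W_j$ are at distance at least $c3^{-j}$. Applied to the two endpoints, Lemma 4(c) also gives $2^j\le C\ell_j^{p-1}$.

Define $z_1,z_2,\ldots\in K_p\times K_p\times\{0,1\}$ by listing phases $0,1,2,\dots$ in order:

- phase $2j$ consists of the points $(x,\varphi^j,0)$, as $x$ runs along $W_j$;
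- phase $2j+1$ consists of the points $(\varphi^{j+1},y,1)$, as $y$ runs along $W_j$.

The differences $z_{t+1}-z_t$ take at most $M=4p+2$ values.

Suppose that $z_t$ belongs to phase $2j$ or $2j+1$, and let $u>t$. If $z_u$ is in the same phase, then $|z_t-z_u|\ge c3^{-j}$. If it is in a phase of the opposite parity, the third coordinates differ by $1$. If it is in a later phase of the same parity, the frozen coordinates differ by at least $\varphi^{j+1}/2\ge3^{-j}/6$.

For $j\ge1$ we have $t\ge\ell_{j-1}$. Hence $3^j\le4^j\le Ct^{2(p-1)}$, and this also holds for $j=0$. Therefore
$$|z_t-z_u|\ge c\,t^{-2(p-1)}\qquad(t<u).\tag{3}$$

Let $Y=\{z_t-z_u:t,u\ge1\}\subseteq[-4,4]^3$, and let $X$ be the set of first coordinates of points of $K-K$. Then $N(Y,\delta)\le C\delta^{-4\tau}$ and $N(X,\delta)\le C\delta^{-2\tau}$.

Let $\beta\in(0,1)$ and $\beta_n=\beta4^{-n}$. For each $n\ge0$, choose $\beta_n$-dense subsets
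$$Y_n\subseteq\{y\in Y:|y|\ge2^{-n}\},\qquad X_n\subseteq X,$$
such that $Y_n\times X_n$ has at most $C\beta_n^{-6\tau}$ elements.

Choose $w$ uniformly in $[-1,1]^3$. For fixed $(y,x)\in Y_n\times X_n$, the probability that $|w\cdot y+x|\le5\beta_n$ is at most $5\beta_n2^n$. The sum of all these probabilities is at most
$$C\beta^{1-6\tau}\sum_{n\ge0}2^{-(1-12\tau)n},$$
which is less than $1$ for small $\beta=\beta(\tau,C_0)$. Fix $w$ avoiding all these events.

By approximation, $|w\cdot y+x|\ge\beta_n$ for all $x\in X$ and all $y\in Y$ with $|y|\ge2^{-n}$. Taking the least such $n$ gives
$$|w\cdot y+x|\ge\beta|y|^2/16\qquad(y\in Y,\ x\in X).\tag{4}$$
Put $q_t=(w\cdot z_t,0,\dots,0)$. Properties (i) and (ii) are inherited from $(z_t)$. Property (iii), with $a=4(p-1)$, follows from (3) and (4). ∎

**Lemma 6 (Beneš network [1]).** *Let $D$ be a finite set and $n\ge1$. Every permutation $\pi$ of $D^n$ is a composition of $2n-1$ permutations, each changing only one coordinate. These coordinates are, in order, $1,2,\dots,n,\dots,2,1$.*

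*Proof.* The case $n=1$ is trivial. For $n>1$, let $w'$ denote the word $w$ with its first letter deleted. Form a bipartite multigraph on two copies of $D^{n-1}$, with an edge from $w'$ to $(\pi w)'$ for each $w\in D^n$. It is $|D|$-regular, so by König's theorem it has a proper edge colouring $\chi:D^n\to D$. Thus $\pi$ factors into three permutations:
$$w\mapsto(\chi(w),w')\mapsto(\chi(w),(\pi w)')\mapsto\pi w.$$
Apply induction to the middle one, separately for each value of the first letter. ∎

## 3. The construction

### 3.1. Parameters

By (H), the sets $A$ and $B$ have null boundaries and nonempty interiors. Projecting a boundary to a hyperplane shows that $s\ge k-1$. After scaling both sets by the same factor and translating them, we may assume that
$$[-61,61]^k\subseteq A\cap B.$$

Put $\tau=\min(\zeta/3,1/13)$ and $V=\{-1,0,1\}^k$. For $r\ge r(\tau)$, let
$$K=\{(10+x)v:x\in K_r,\ v\in V\}\subseteq[-12,12]^k.$$
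Note that $0\in K$. By Lemma 4(b), Lemma 5 applies to $K$ with constants $a,M,c_0$ that are **independent of $r$**. Let $(q_t)$ be the resulting sequence.

Fix $\sigma_0\in(s,k)$. Choose $\kappa>0$ and an integer $r_1\ge r(\tau)$ such that
$$\frac{\sigma_0(1+1/r_1)}k\le1-2\kappa,\qquad r_1\ge\frac{6a}\kappa.\tag{5}$$
Now let $r\ge r_1$ be arbitrary. Put
$$\theta=\theta_r,\qquad\delta_i=\theta^{i^2}.$$
By (2),
$$2^{2i+1}<\delta_i/\delta_{i+1}<2^{4i+2}.\tag{6}$$

The construction starts at a level $i_0\ge1$, which will be chosen independently of $r$. The letter $\sigma$ denotes any number in $(s,\sigma_0]$, and $\sigma'=\sigma(1+1/r)<k$. In §§3.2–3.4, implied constants may depend on $A,B,\sigma$, but not on $r$, $i_0$ or $i$.

### 3.2. Cells

The *cells of level $i_0$* are the cubes $\delta_{i_0}(z+[0,1)^k)$ with $z\in\mathbb Z^k$. To obtain the *children* of a level-$i$ cell, cut it by the grid of side $\delta_{i+1}$ anchored at its lower corner. The nonempty parts are cells of level $i+1$. Thus a level-$i$ cell is a box with sides at most $\delta_i$. Call it *regular* if all its sides equal $\delta_i$.

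Let $U\subseteq A\cap B$ be the union of the level-$i_0$ cells that meet $[-60,60]^k$. Let $\mathcal A_{i_0}^+$ consist of the level-$i_0$ cells outside $U$ that meet $A$. Define $\mathcal B_{i_0}^+$ likewise.

Suppose that $\mathcal A_i^+$ and $\mathcal B_i^+$ are defined. A member of $\mathcal A_i^+$ is *full* if it is regular and contained in $A$. A member of $\mathcal B_i^+$ is *full* if it is regular and contained in $B$.

Pair full members of $\mathcal A_i^+$ with full members of $\mathcal B_i^+$ until one side has none left. Let $\mathcal A_i$ and $\mathcal B_i$ be the families of unpaired cells. Let $\mathcal A_{i+1}^+$ consist of those children of members of $\mathcal A_i$ that meet $A$, and define $\mathcal B_{i+1}^+$ likewise.

**Lemma 7.** *The number $n_i=|\mathcal A_i|+|\mathcal B_i|$ satisfies $n_i=O(\delta_i^{-\sigma})$.*

*Proof.* Equal volumes have been removed from $A$ and $B$, so
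$$\lambda\Big(A\cap\bigcup\mathcal A_i\Big)=\lambda\Big(B\cap\bigcup\mathcal B_i\Big).$$
One of the two families has no full cell. By this equality, its size bounds the number of full cells in the other. Hence $n_i$ is at most twice the number of cells that are not full.

A regular cell of $\mathcal A_i$ that is not full meets $\partial A$. Such cells are disjoint cubes of side $\delta_i$, so there are at most $3^kN(\partial A,\delta_i)=O(\delta_i^{-\sigma})$ of them. The same holds for $B$.

There are no irregular cells at level $i_0$. For $i>i_0$, an irregular child is last in its parent in some coordinate direction. So each parent has at most $k(2\delta_{i-1}/\delta_i)^{k-1}$ irregular children.

It follows that $u_i=n_i\delta_i^\sigma$ satisfies $u_{i_0}=O(1)$ and, by (6),
$$u_i\le O(1)+k2^k\,2^{-(2i-1)(\sigma-k+1)}\,u_{i-1}.$$
Since $\sigma>k-1$, the coefficient of $u_{i-1}$ is always at most $k2^k$. It is at most $1/2$ beyond an index depending only on $k$ and $\sigma$. Thus $u_i=O(1)$. ∎

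Put $S_{i_0}=n_{i_0}$, and $S_i=|\mathcal A_i^+|+|\mathcal B_i^+|$ for $i>i_0$. Lemma 7 and (6) give
$$S_i\le2^{O(i)}\delta_i^{-\sigma}.\tag{7}$$
Let $\nu_i$ be the largest integer at most $i^2$ with $2^{k(i^2-\nu_i)}\ge S_i$, and set
$$\mu_i=\min(\nu_i-4i-2,\ \nu_{i+1}),\qquad\rho_i=\theta^{\mu_i}.$$
By (2) and (7),
$$\mu_i\ge(1-\sigma'/k)\,i^2-O(i).\tag{8}$$
Apply this with $\sigma=\sigma_0$ and use (5). If $i_0$ is large enough, independently of $r$, then
$$\mu_i\ge\kappa i^2\quad\text{and}\quad\rho_i\le2^{-\kappa i^2}\qquad(i\ge i_0).\tag{9}$$

### 3.3. Packing the cells

For integers $0\le\mu\le n$, a *$(\mu,n)$-slot* is a cube
$$\sum_{j=\mu+1}^n d_j\theta^j+[0,\theta^n)^k,\qquad d_j\in\{0,1\}^k.$$
We call the $d_j$ its *digits*. Since $2\theta<1$, these $2^{k(n-\mu)}$ cubes are pairwise disjoint and lie in $[0,\theta^\mu)^k$. A $(\mu,n)$-slot is also a $(\mu',n)$-slot for $0\le\mu'\le\mu$. A translated cell is *parked* in a slot if it lies in the slot and has the same lower corner.

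A *placement* of a family of cells assigns a translation to each cell so that the translated cells are pairwise disjoint. A *move of index $j$* passes from one placement to another by translating each cell by $\theta^jv$, where $v\in V$ may depend on the cell. The $A$-cells and the $B$-cells are placed separately, so an $A$-cell may overlap a $B$-cell.

Initially, park the cells of $\mathcal A_{i_0}$ in distinct $(\nu_{i_0},i_0^2)$-slots, and do the same for $\mathcal B_{i_0}$. For $i=i_0,i_0+1,\dots$, *stage $i$* is the procedure in the next lemma. After it, we discard the paired cells and begin stage $i+1$.

**Lemma 8.** *Suppose that each of $\mathcal A_i$ and $\mathcal B_i$ is parked in distinct $(\nu_i,i^2)$-slots. Start from the induced placements of $\mathcal A_{i+1}^+$ and $\mathcal B_{i+1}^+$. In at most $2^{4i+4}$ moves, each of these two families can be parked in distinct $(\nu_{i+1},(i+1)^2)$-slots, with paired cells in the same slot.*

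*Both families use the same sequence of indices, all in $[0,(i+1)^2]$. All the placements lie in $[0,\rho_i)^k$.*

*Proof.* Let $h=4i+2$. By (6), the lower corner of a child differs from that of its parent by $\delta_{i+1}y$, for some $y\in\{0,\dots,2^h-1\}^k$.

*Step 1: separate the children.* Encode $y$ injectively by $h$ digits $d_j\in\{0,1\}^k$, indexed by $\nu_i-h<j\le\nu_i$. For each such $j$ in turn, translate every child by its own $d_j\theta^j$.

At each moment, a child lies in the $(\nu_i-h,\nu_i)$-slot given by the digits added so far. Children in the same such slot have been translated equally, so they remain disjoint. After these $h$ moves, each child lies in its own $(\nu_i-h,i^2)$-slot.

*Step 2: move to the corners.* Make $2^h$ moves of index $(i+1)^2$, each reducing every positive coordinate of $y$ by one. Each child stays in its own slot and ends at the lower corner. Padding with zero digits, we see that the children are now parked in distinct $(\mu_i,(i+1)^2)$-slots.

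*Step 3: rearrange.* There are at least $S_{i+1}$ slots of type $(\nu_{i+1},(i+1)^2)$, so destinations can be chosen as required. For each family, extend the assignment of destinations to a permutation of all $(\mu_i,(i+1)^2)$-slots. Apply Lemma 6 to the words of digits. A permutation that changes only digit $j$ gives a move of index $j$, so fewer than $2(i+1)^2$ moves are needed.

The total is at most $h+2^h+2(i+1)^2\le2^{4i+4}$. ∎

### 3.4. Frames

We now break each move into steps from a fixed finite set. If a move translates a cell by $\theta^jv$, do the following instead:

1. translate the cell by $10v$;
2. translate it by $v$ times each successive step of the walk $P_j$;
3. translate it by $-10v$.

All cells take these steps simultaneously. At an intermediate moment, the cells with vector $v$ lie in $(10+x)v+[0,\rho_i)^k$, where $x\in K_r$ is the current term of $P_j$. These cubes are disjoint for distinct $v$, and cells with the same $v$ have been translated equally. So every intermediate configuration is a placement.

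The *frames* of stage $i$ are the successive placements of $\mathcal A_{i+1}^+$ and $\mathcal B_{i+1}^+$ obtained in this way, including the initial and final ones. Number the frames of all stages consecutively by *times* $t=1,2,\dots$, and let $i(t)$ be the stage of time $t$. At a time in stage $i$, each family lies in at most $3^k$ cubes of side $\rho_i$ whose lower corners belong to $K$.

By Lemmas 4(a) and 8, the last time $T_i$ of stage $i$ satisfies
$$T_i\le i\Big(1+2^{4i+4}\big(2+3^{(i+1)^2/(r-1)}\big)\Big)\le2^{3i^2/r+O(i)}.\tag{10}$$
By (5), $T_i^a\le2^{\kappa i^2/2+O(ai)}$. We can therefore fix $i_0$, independently of $r$, so that (9) holds and
$$2^{-\kappa i^2}\le\tfrac12c_0T_i^{-a}\qquad(i\ge i_0).\tag{11}$$

Let $b=(40,0,\dots,0)$ and
$$R_t=q_t+K+[0,\rho_{i(t)})^k+\{0,b\}.$$
The part of $R_t$ corresponding to $0$ lies in $[-17,18]^k$, and the other part lies in the translate of this cube by $b$. These two cubes are at distance $5$, and both lie in $U$.

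If $t<u$, then both $\rho_{i(t)}$ and $\rho_{i(u)}$ are at most $2^{-\kappa i(t)^2}\le\frac12c_0t^{-a}$. Hence Lemma 5(iii) gives
$$\operatorname{dist}(R_t,R_u)\ge\tfrac12c_0t^{-a}\qquad(t<u).\tag{12}$$

### 3.5. The equidecomposition

For a time $t$ in stage $i$, put
$$A^t=A\cap\bigcup\mathcal A_{i+1}^+,\qquad B^t=B\cap\bigcup\mathcal B_{i+1}^+.$$
The placements at time $t$ define injections $f_t:A^t\to\mathbb R^k$ and $g_t:B^t\to\mathbb R^k$.

The sets $A^t$ and $B^t$ decrease with $t$. They change only between stages, when the paired cells are discarded and no remaining point moves. Paired cells are full and are parked in the same slot. Thus, for every $t$,
$$f_t(A^t\setminus A^{t+1})=g_t(B^t\setminus B^{t+1}).\tag{13}$$

Define $F_t=f_t+q_t$ and $G_t=g_t+q_t+b$. The sets $F_t(A^t)$ and $G_t(B^t)$ lie in the two parts of $R_t$. By (12), all these sets, over all $t$, are pairwise disjoint. Let $H\subseteq U$ be their union.

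Define $\Phi:A\to B$ by the following rules.

1. Translate each paired cell of $\mathcal A_{i_0}^+$ onto its partner.
2. For $x\in A^1$, send $x$ to $F_1(x)$.
3. For $t\ge1$ and $x\in A^{t+1}$, send $F_t(x)$ to $F_{t+1}(x)$.
4. For $t\ge1$ and $x\in A^t\setminus A^{t+1}$, send $F_t(x)$ to $F_t(x)+b$.
5. For $t\ge1$ and $y\in B^{t+1}$, send $G_{t+1}(y)$ to $G_t(y)$.
6. For $y\in B^1$, send $G_1(y)$ to $y$.
7. Fix every point of $U\setminus H$.

Each rule is injective. The domains of rules 1 and 2 partition $A\setminus U$, and those of rules 3–6 partition $H$.

The images of rules 2 and 3 partition $\bigcup_tF_t(A^t)$. By (13), the images of rules 4 and 5 partition $\bigcup_tG_t(B^t)$. The images of rules 1 and 6 partition $B\setminus U$. Hence $\Phi$ is a bijection.

We count the values of the displacement $\Phi(x)-x$. The differences $f_{t+1}-f_t$ and $g_{t+1}-g_t$ take values in
$$10V\cup V\cup\theta V\cup\dots\cup\theta^{r-1}V.$$
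So rules 3, 4, 5 and 7 use at most $2M3^k(r+1)+2$ vectors. Rules 1, 2 and 6 use at most $|\mathcal A_{i_0}^+|+|\mathcal B_{i_0}^+|$ vectors. This last number is bounded independently of $r$, since $\delta_{i_0}\ge3^{-i_0^2}$.

Let $A_1,\dots,A_m$ be the level sets of the displacement. They form an equidecomposition of $A$ and $B$ with
$$m\le C(A,B,\zeta)\,r.\tag{14}$$

## 4. Regularity of the pieces

### 4.1. Local structure

The *initial tiles* are the nonempty sets $A\cap Q$, where $Q$ is any cell of level $i_0$. For a time $t$ in stage $i$, the *tiles of time $t$* are the sets
$$F_t(A\cap Q)\quad(Q\in\mathcal A_{i+1}^+),\qquad G_t(B\cap Q)\quad(Q\in\mathcal B_{i+1}^+).$$
Every tile has the form allowed in Theorem 1(c).

The displacement of $\Phi$ is constant on each tile of time $t$. It is also constant on each initial tile with $H$ removed. Therefore the collection of tiles containing a point determines whether the point lies in $A$ and, if so, in which piece.

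Put
$$Z=\bigcap_{T\ge1}\overline{\bigcup_{t\ge T}R_t},\qquad Z^*=\overline{\{q_t:t\ge1\}+K+\{0,b\}}.$$
The set $Z$ is compact. Since $\rho_i\to0$, we have $Z\subseteq Z^*$, and $\dim Z^*\le3\tau\le\zeta$. By (12), $Z$ misses every $\overline{R_t}$. Hence $Z\subseteq U\setminus H$, so $Z$ lies in the piece with displacement $0$.

A point $x\notin Z$ has a neighbourhood meeting only finitely many $R_t$, and so only finitely many tiles. Shrink this neighbourhood so that it meets only tiles whose closures contain $x$.

Among pairwise disjoint boxes, at most $2^k$ have $x$ in their closure. Indeed, each such box contains the part near $x$ of one of the $2^k$ open orthants at $x$. Also, by (12), $x$ lies in at most one $\overline{R_t}$. So the neighbourhood meets at most $2^k$ initial tiles and at most $2^k$ other tiles. This proves Theorem 1(c). It also shows that
$$\partial A_l\subseteq Z\cup\bigcup_{\text{tiles }E}\partial E.\tag{15}$$

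### 4.2. Box dimension

Fix $r$ and $\sigma\in(s,\sigma_0]$, and let $\delta\to0$. We cover the right side of (15) by cubes of side $\delta$.

Let $I$ be the least positive integer with $2^{-\kappa I^2}\le\delta$. Then $2^{O(I)}=\delta^{-o(1)}$, and (10) gives
$$T_I\le\delta^{-3/(\kappa r)-o(1)}.\tag{16}$$

The boundaries of the finitely many initial tiles need $O(\delta^{-\sigma})$ cubes. By (9), the set $Z$ and the closures of all tiles from stages $i\ge I$ lie within distance $\delta$ of $Z^*$. Together they need at most $\delta^{-\zeta-o(1)}$ cubes.

Now fix a time $t$ in a stage $i<I$. We claim that the boundaries of all tiles of time $t$ need at most $2^{O(i)}\delta^{-\sigma'}$ cubes.

*Case 1: $\delta_{i+1}\ge\delta$.* Consider $Q\in\mathcal A_{i+1}^+$; the argument for $B$ is the same. The boundary of its tile lies in a translate of $\partial Q\cup(\partial A\cap Q)$. Cover the latter set by two kinds of cubes of the $\delta$-grid: those meeting $\partial Q$, and those contained in $Q$ and meeting $\partial A$.

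The cells $Q$ are disjoint, so there are $O(\delta^{-\sigma})$ cubes of the second kind in total. By (7) and $\sigma>k-1$, the total number of the first kind is at most
$$2^{O(i)}\delta_{i+1}^{-\sigma}(\delta_{i+1}/\delta)^{k-1}\le2^{O(i)}\delta^{-\sigma}.$$

*Case 2: $\delta_{i+1}<\delta$.* The tiles lie in $2\cdot3^k$ cubes of side $\rho_i$. By (8), (2) and (6),
$$\rho_i\le2^{O(i)}\delta_{i+1}^{1-\sigma'/k}\le2^{O(i)}\delta^{1-\sigma'/k}.$$
So $O((1+\rho_i/\delta)^k)\le2^{O(i)}\delta^{-\sigma'}$ cubes suffice. This proves the claim.

Sum over the at most $T_I$ times in question, use (16), and let $\sigma\downarrow s$. We obtain
$$\dim\partial A_l\le\max\Big(\zeta,\ s+\frac{k+3/\kappa}{r}\Big).$$
Take $r=\max\big(r_1,\lceil(k+3/\kappa)/\varepsilon\rceil\big)$. This gives (b), and (14) gives (a). **Theorem 1 is proved.** ∎

### 4.3. Hausdorff dimension and locally closed pieces

By (15), each $\partial A_l$ is covered by $Z$, countably many hyperplanes, and countably many translates of $\partial A$ and $\partial B$. For $k\ge2$ and $\zeta\le1$, the Hausdorff dimensions therefore satisfy
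$$\dim_H\partial A_l\le\max(\dim_H\partial A,\dim_H\partial B).$$
By (1), this bound is optimal.

To obtain locally closed pieces, we use Hausdorff's classical method of iterated residues (see [2]).

**Lemma 9.** *Let $O\subseteq\mathbb R^k$ be open and $E\subseteq O$. Suppose that, near every point of $O$, the set $E$ agrees with a Boolean combination of at most $p$ closed sets. Then $E$ is a disjoint union of at most $p+1$ locally closed sets whose boundaries lie in $\partial E$.*

*Proof.* Put $E_0=E$ and $E_{n+1}=(\overline{E_n}\cap O)\setminus E_n$. Then $E_{n+2}\subseteq E_n$, and
$$E_n\setminus E_{n+2}=(\overline{E_n}\cap O)\setminus\overline{E_{n+1}}$$
is locally closed. The set $E_n$ lies in $E$ for even $n$ and is disjoint from $E$ for odd $n$.

Let $W\subseteq O$ be an open set on which $E$ agrees with a Boolean combination of closed sets $C_1,\dots,C_p$. Let $h(x)$ be the number of these sets that contain $x$. We show by induction that $h\ge n$ on $E_n\cap W$.

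Given $x\in E_{n+1}\cap W$, choose $y\in E_n\cap W$ so close to $x$ that every $C_j$ containing $y$ also contains $x$. Exactly one of $x,y$ lies in $E$, so $h(x)>h(y)\ge n$.

Hence $E_{p+1}=\emptyset$, and the sets $E_n\setminus E_{n+2}$ with $n\le p$ even partition $E$. For $n\ge1$ we have $E_n\subseteq\partial E$. So, outside $\partial E$, the first part agrees with $E$ and the other parts are empty. This gives the assertion about boundaries. ∎

Suppose that $A$ and $B$ satisfy (H) and are Boolean combinations of open sets. By Theorem 1(c), Lemma 9 applies to each $A_l\setminus Z$, with $O=\mathbb R^k\setminus Z$ and with $p$ depending only on $A$ and $B$. Refine the pieces accordingly, and make $Z$ a separate piece.

All pieces are now locally closed. Their number has grown by a bounded factor, and their boundaries lie in $Z\cup\bigcup_l\partial A_l$.

For the disk and the square, take $\zeta=1/2$. Then $Z$ has length zero, and the rest of each boundary lies in countably many lines and circles. **This proves Corollary 2.** ∎

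## 5. Proof of Theorem 3

We view an equidecomposition as a flow on the orbits of a translation group, as in [7]. Differencing across the circle gives a flow that has a source and no nearby sinks. This flow must travel far, and it can do so only near the boundaries of the pieces.

In this section, distances in the plane are Euclidean, and constants may depend on $m$. Let $D$ be the closed unit disk and $S$ a closed square, with
$$D=\bigsqcup_{l=1}^mA_l,\qquad S=\bigsqcup_{l=1}^m(A_l+v_l).$$
For $n\in\mathbb Z^m$ put $v(n)=\sum_ln_lv_l$, and let $\Lambda_j=\{n\in\mathbb Z^m:\|n\|_\infty\le j\}$. For small $\delta>0$, let
$$\Omega=\{x:\big||x|-1\big|\le\delta\},$$
and let $E$ be the closed $4\delta$-neighbourhood of $\bigcup_l\partial A_l$. It suffices to prove that
$$\lambda(E)\ge c\,\delta^{1-1/(2m)}.\tag{17}$$
Indeed, (17) gives $N(\bigcup_l\partial A_l,\delta)\ge c'\delta^{-1-1/(2m)}$.

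**Step 1: good points.** Uniformly in $v\in\mathbb R^2$, each of the following conditions holds on a subset of $\Omega$ of area $O(\delta^{3/2})$:

(α) $\operatorname{dist}(x+v,\partial S)\le4\delta$;

(β) $|v|\ge\sqrt\delta$ and $\big||x+v|-1\big|\le4\delta$.

For (α), note that any strip of width $O(\delta)$ meets $\Omega$ in area $O(\delta^{3/2})$.

Condition (β) implies $\big|2x\cdot v+|v|^2\big|\le12\delta$. This confines $x$ to a strip of width $12\delta/|v|$ whose central line is at distance $|v|/2$ from the origin. If $|v|\ge1$, the preceding observation applies. If $\sqrt\delta\le|v|<1$, the width is $O(\sqrt\delta)$. In that case each line in the strip passes within $3/4$ of the origin, and so meets $\Omega$ in length $O(\delta)$.

Let $L$ be the largest even integer not exceeding $c_1\delta^{-1/(2m)}$, where $c_1>0$ is a small constant. Let $G$ be the set of $x\in\Omega$ for which neither (α) nor (β) holds for any $v=v(n)$ with $n\in\Lambda_{2L}$. Since $\lambda(\Omega)=4\pi\delta$, a small enough $c_1$ ensures that $\lambda(G)\ge\delta$.

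**Step 2: many translates of a good point lie in $E$.** Fix $x\in G$ and put $\omega=x/|x|$. For a set $X\subseteq\mathbb R^2$, define
$$J_X(y)=\mathbf 1_X(y-4\delta\omega)-\mathbf 1_X(y+4\delta\omega).$$
This vanishes unless $y$ is within $4\delta$ of $\partial X$. The equidecomposition gives
$$J_D(y)-J_S(y)=\sum_{l=1}^m\big(J_{A_l}(y)-J_{A_l}(y-v_l)\big).\tag{18}$$

Let $y=x+v(n)$ with $n\in\Lambda_L$. Since (α) fails, $J_S(y)=0$. Also $J_D(y)\ge0$. Otherwise we would have $\big||y|-1\big|\le4\delta$ and $y\cdot\omega<0$. The latter forces $|v(n)|>1-\delta$, so (β) would hold.

Define
$$p(x)=\#\{n\in\Lambda_{L/2}:|v(n)|<\sqrt\delta,\ |v(n)\cdot\omega|\le\delta\}.$$
The choice $n=0$ shows that $p(x)\ge1$. For each $n$ counted here, $J_D(x+v(n))=1$, because
$$|x+v(n)-4\delta\omega|^2\le(1-2\delta)^2+\delta<1,\qquad |x+v(n)+4\delta\omega|\ge1+2\delta.$$

Let $L/2\le j<L$, and sum (18) over $y=x+v(n)$ with $n\in\Lambda_j$. The left side is at least $p(x)$. For each $l$, the right side telescopes in the $l$-th coordinate. Thus
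$$p(x)\le m\,\#\{n:\|n\|_\infty\in\{j,j+1\},\ x+v(n)\in E\}.$$
Summing over $j$ gives
$$\#\{n\in\Lambda_L:x+v(n)\in E\}\ge\frac{L\,p(x)}{4m}.\tag{19}$$

**Step 3: overlaps.** For $y\in\mathbb R^2$, let
$$M(y)=\#\{n'\in\Lambda_L:y-v(n')\in\Omega\}.$$
We claim that, for $x\in G$ and $n\in\Lambda_L$,
$$1\le M(x+v(n))\le24\cdot8^m\,p(x).\tag{20}$$

The lower bound comes from $n'=n$. For each $n'$ that is counted, $u=n-n'$ lies in $\Lambda_{2L}$ and satisfies $x+v(u)\in\Omega$. Since (β) fails, $|v(u)|<\sqrt\delta$. Comparing $|x+v(u)|^2$ with $|x|^2$ then gives $|v(u)\cdot\omega|\le3\delta$. So, with $\omega^\perp$ a unit vector perpendicular to $\omega$,
$$\big(u,\ v(u)\cdot\omega,\ v(u)\cdot\omega^\perp\big)\in[-2L,2L]^m\times[-3\delta,3\delta]\times[-\sqrt\delta,\sqrt\delta].$$

Divide this region into $24\cdot8^m$ parts with sides $L/2,\dots,L/2,\delta,\sqrt\delta/2$. If $u$ and $u'$ fall in the same part, then $u-u'$ is counted by $p(x)$. So each part contains at most $p(x)$ of the vectors $u$, which proves (20).

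**Step 4: integration.** For every $y$ we have $\sum_{n\in\Lambda_L}\mathbf 1_G(y-v(n))\le M(y)$. Changing variables, and then using (19) and (20), we get
$$\lambda(E)\ \ge\ \int_G\sum_{n\in\Lambda_L}\frac{\mathbf 1_E(x+v(n))}{M(x+v(n))}\,dx\ \ge\ \frac{L\,\lambda(G)}{96\,m\,8^m}\ \ge\ c\,\delta^{1-1/(2m)}.$$
This is (17). No measurability of the pieces was used. ∎
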